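\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{noTitle}[equation]{}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Mapping class groups of rational surfaces]
{Symplectic mapping class groups of rational surfaces need not be finitely generated}
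\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an open set of symplectic classes on $\CP^2$ blown up ten or more times, we show that the symplectic Torelli group maps onto a free abelian group of infinite rank. The examples include projective surfaces without Lagrangian spheres. It follows that the space of symplectic embeddings of ten balls into a four-ball can have an infinitely generated fundamental group. The proof counts holomorphic tori in families, one smooth knot type at a time.
\end{abstract}

\maketitle

\section{Introduction}

\begin{Question}\label{Q}
On a symplectic blowup of $\CP^2$, is every homologically trivial symplectomorphism a product of Dehn--Seidel twists and a Hamiltonian diffeomorphism?
\end{Question}

We write $\Symp_h(M,\omega)$ for the group of symplectomorphisms that act trivially on homology. The \emph{symplectic mapping class group} is $\pi_0\Symp(M,\omega)$, and the \emph{symplectic Torelli group} is $\pi_0\Symp_h(M,\omega)$. For a blowup of $\CP^2$ the second group equals $\Symp_h/\Ham$. It has finite index in the first, because the intersection form is definite on $[\omega]^\perp$.

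Question \ref{Q} is a form of a question of Donaldson. It arose in the study of cyclic actions when Chiang and Kessler \cite{CK} found a homologically trivial involution of a six-fold blowup of $\CP^2$ that lies in no Hamiltonian circle action. They asked whether it is Hamiltonian, comes from a Dehn--Seidel twist, or is an exotic symplectomorphism of some other kind. Li--Li--Wu \cite{LLW} showed that it is Hamiltonian. They also answered Question \ref{Q} affirmatively whenever $c_1\cdot[\omega]>0$, which covers all forms on blowups at nine or fewer points.

We show that exotic symplectomorphisms of another kind appear with the tenth blowup, and that infinitely many of them are independent. Let $M_k$ be $\CP^2$ blown up $k$ times. We consider blowup forms for which a line has area $1$ and the exceptional spheres have areas
\begin{equation}\label{sizes}
\tfrac13>\delta_1\geq\dots\geq\delta_k>0 .
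\end{equation}
Such a form exists exactly when $\sum\delta_i^2<1$. The area of a cubic through the first nine points is
\[
\eps=3-\delta_1-\dots-\delta_9>0 .
\]
Let $\Z^\infty$ denote the free abelian group of countably infinite rank.

\begin{Theorem}\label{main}
Let $k\geq10$, and let $\omega$ be a blowup form on $M_k$ that satisfies \eqref{sizes}.
\begin{enumerate}[\upshape(i)]
\item If $\delta_{10}>3\eps$, there is a surjective homomorphism $\pi_0\Symp_h(M_k,\omega)\to\Z^\infty$. In particular, $\pi_0\Symp(M_k,\omega)$ is not finitely generated.
\item If $\delta_{10}<\eps$, then $\Symp_h(M_k,\omega)=\Ham(M_k,\omega)$.
\end{enumerate}
\end{Theorem}

Part (i) is the main result. Part (ii) is contained in \cite{LLW} when $c_1\cdot[\omega]>0$; it shows that the sign of $c_1\cdot[\omega]$ alone does not decide the matter. We do not treat the range $\eps\leq\delta_{10}\leq3\eps$.

\begin{Corollary}\label{projective}
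For every $k\geq10$ there is a blowup of $\CP^2$ at $k$ points with an integral K\"ahler form such that there are no Lagrangian spheres, every symplectomorphism is smoothly isotopic to the identity, and the symplectic mapping class group maps onto $\Z^\infty$.
\end{Corollary}

Let $B(\delta)\subset\C^2$ be the closed ball of capacity $\pi r^2=\delta$. McDuff \cite{McD1} proved that the space of packings of a four-ball by balls of given capacities is connected. For work on the homotopy types of spaces of packings, see \cite{LP,AKP}.

\begin{Corollary}\label{balls}
Under the hypotheses of Theorem \ref{main}(i), the fundamental group of the space of symplectic embeddings of $B(\delta_1)\sqcup\dots\sqcup B(\delta_k)$ into the interior of $B(1)$, or into $\CP^2$, maps onto $\Z^\infty$.
\end{Corollary}

After scaling, this applies to nine balls of capacity $34$ and one of capacity $10$ in a ball of capacity $103$.

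The idea of the proof is the following. The rational elliptic surface $M_9$ contains symplectic tori of area $3\eps$ in infinitely many smooth knot types, all homologous to three times the fiber. A holomorphic curve of this area cannot pass through the center of a standard ball of capacity $\delta_{10}>3\eps$. So a loop of such balls has a linking number with the holomorphic tori. We show that the linking number is well defined for each knot type separately, with finitely many exceptions. To realize it, we move a tiny ball once around a knotted torus, and then enlarge the ball by inflation.

Linking numbers of families of symplectic forms with holomorphic curves are due to Kronheimer \cite{Kr}. The mapping classes that we construct are instances of the elliptic twists of Shevchishin--Smirnov \cite{ShS}. The knotted tori come from Fintushel--Stern \cite{FS2} and Etg\"u--Park \cite{EP}, and our treatment of multiple covers follows Taubes \cite{Ta}; see also \cite{We}. The new ingredient is the refinement of the count by knot type. It is analogous to the persistence of isotopy classes of periodic orbits in dynamics \cite{AF}. Infinitely generated symplectic Torelli groups were previously found for K3 surfaces \cite{SS,Sm1} and for blowups of four-tori \cite{Sm2}. Donaldson's question was answered negatively for certain non-rational simply connected manifolds in \cite{KLMM}, by means of symplectomorphisms that are not smoothly isotopic to the identity.

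Sections \ref{sec-blowups} and \ref{sec-taming} prepare the tools on families of blowups and on taming forms. In Section \ref{sec-count} we set up the count of tori. The two parts of Theorem \ref{main} are proved in Sections \ref{sec-infinite} and \ref{sec-trivial}, and the corollaries in Section \ref{sec-remarks}.

\section{Blowups of $\CP^2$}\label{sec-blowups}

\subsection*{Blowup forms}

We identify $H_2(M_k)$ with $H^2(M_k)$. We write $(d;m_1,\dots,m_k)$ for the class $dL-\sum m_iE_i$, where $L$ is the class of a line and the $E_i$ are the classes of the exceptional divisors. A \emph{blowup form} is a symplectic form for which $L,E_1,\dots,E_k$ have disjoint embedded symplectic spheres as representatives. An \emph{exceptional class} is the class of an embedded symplectic sphere of square $-1$. For a class $A$ put
\[
I(A)=\tfrac12(A^2+c_1\cdot A),\qquad c_1=(3;1,\dots,1).
\]
We use the following known facts; see \cite{LL,McD1,KK}.

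\begin{enumerate}[\upshape(B1)]
\item A symplectic form is a blowup form if and only if its first Chern class is $c_1$. Cohomologous blowup forms are related by a homologically trivial diffeomorphism. The classes of blowup forms make up an open cone.
\item The set of exceptional classes is the same for all blowup forms. It is preserved by permutations of the $E_i$ and by the reflection in $L-E_1-E_2-E_3$. An exceptional class pairs non-negatively with $L$ and with every other exceptional class. For every tame $J$ it is represented by a stable $J$-holomorphic map of genus zero.
\item If $b$ is a rational class of a blowup form and $N$ is large and divisible, then $A=Nb$ has non-zero Gromov invariant. So for every $J$ tamed by a blowup form there is a $J$-holomorphic cycle in the class $A$, possibly reducible and non-reduced, through any $I(A)$ points.
\item (Light cone lemma.) Two classes of non-negative square and positive area pair non-negatively. They pair positively if one of them has positive square.
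\end{enumerate}

Assume \eqref{sizes}. An exceptional class $(d;m_1,\dots,m_k)$ other than the $E_i$ has $m_i\geq0$ and $\sum m_i=3d-1$. Its area therefore satisfies
\begin{equation}\label{third}
d-\sum m_i\delta_i>\tfrac13 .
\end{equation}

\subsection*{Holomorphic curves}

By a \emph{$J$-curve} we mean the image $C$ of a simple $J$-holomorphic map from a closed connected Riemann surface. If the surface has genus $g$, we put $\ind C=c_1\cdot C+g-1$, which is half the expected dimension of the moduli space. By the adjunction formula there is an integer $n(C)\geq0$, zero exactly when $C$ is embedded, such that
\begin{equation}\label{adjunction}
I([C])=\ind C+n(C),\qquad C^2=\ind C+g-1+2n(C).
\end{equation}
We refer to \cite{MS} for positivity of intersections and for the standard transversality arguments.

\begin{Lemma}\label{smallest}
Let $k\geq1$, and let $J$ be tamed by a blowup form that satisfies \eqref{sizes}. Then $E_k$ is represented by an embedded $J$-holomorphic sphere.
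\end{Lemma}

\begin{proof}
By \eqref{third}, $E_k$ has minimal area among the exceptional classes. For $k\geq2$, such a class has an embedded representative for every tame $J$ \cite[Lemma 1.2]{Pi}.

For $k=1$ it suffices to show that there is no $J$-curve of genus zero in a class $(d;m)$ with $3d\leq m$. If $m<0$, such a class has negative area. If $m\geq0$, positivity of the area gives $d\geq1$, and the adjunction inequality $(d-1)(d-2)\geq m(m-1)$ fails.
\end{proof}

\begin{Lemma}\label{negtori}
Let $k\geq3$, let $J$ be tamed by a blowup form on $M_k$, and let $T$ be the class of an embedded $J$-holomorphic torus of square $-1$. Then $k\geq10$, and $a\cdot T\geq\eps-\delta_{10}$ for every class $a=(1;\delta_1,\dots,\delta_k)$ that satisfies \eqref{sizes}.
\end{Lemma}

\begin{proof}
The torus is not a component of a stable curve of genus zero, so $T$ pairs non-negatively with all exceptional classes. Writing $T=(d;m_1,\dots,m_k)$, we get
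\[
m_i\geq0,\qquad \sum m_i=3d+1,\qquad \sum m_i^2=d^2+1 .
\]
By (B2), these relations persist under the following two moves: put the $m_i$ in decreasing order; if $d<m_1+m_2+m_3$, reflect in $L-E_1-E_2-E_3$. Neither move increases $a\cdot T$. The second decreases $d$, which stays non-negative. So we may assume that the $m_i$ are decreasing and that $d\geq m_1+m_2+m_3$.

Then $m:=m_3$ is positive, and
\[
\sum_{i>3}m_i(m-m_i)+\bigl[d(d-3m)-m_1(m_1-m)-m_2(m_2-m)\bigr]=m-1 .
\]
The bracket is at least $(d-m_1)(d-3m)\geq2m(d-3m)$. Hence $d=3m$ and $m_1=m_2=m$. Each index with $0<m_i<m$ contributes at least $m-1$ to the sum, so there is at most one. Since $\sum m_i=9m+1$, we conclude that $T=m(3L-E_1-\dots-E_9)-E_{10}$. Thus $a\cdot T=m\eps-\delta_{10}$.
\end{proof}

\subsection*{Families of blowups}

\begin{Definition}
A \textbf{$k$-family} over a compact manifold $Z$ is a smooth bundle with fiber $M_k$ and homologically trivial transition maps, together with smoothly varying blowup forms $\omega_z$ on the fibers, each of which satisfies \eqref{sizes}. The sizes $\delta_i$ may depend on $z$. A \textbf{deformation} is a $k$-family over $Z\times[0,1]$.
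\end{Definition}

All data are taken to be products near $\partial Z$, so that families can be glued. By Moser's theorem, a family with constant sizes is a bundle with structure group $\Symp_h(M_k,\omega)$. Over a circle it is the mapping torus of its monodromy.

Families can be blown down. Choose tame almost complex structures on the fibers of a $k$-family. The spheres of Lemma \ref{smallest} are unique and automatically regular, so they form a smooth subbundle. Choose a standard neighborhood of it with structure group $U(2)$, and replace the spheres by balls. We get a $(k-1)$-family that contains a bundle of balls $B(\delta_k)$, whose centers form a section. The almost complex structures, and the germs of standard neighborhoods modulo $U(2)$, form contractible spaces; cf.\ \cite[Section 2]{LP}. Hence choices made over $\partial Z$ extend over $Z$.

Conversely, a $(k-1)$-family can be blown up along a section, with any sufficiently small size. Up to deformation, the result depends only on the deformation class of the family with its section. Shrinking the balls shows that every $k$-family is a deformation of such a small blowup.

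Let $P_0$ be the $\CP^2$-bundle over $Z_0=S^2$ given by a generator of $\pi_1PU(3)$. Inductively, let $Z_{k+1}$ be the total space of $P_k$. The pullback of $P_k$ to $Z_{k+1}$ has a tautological section, and we let $P_{k+1}\to Z_{k+1}$ be a small blowup along it. Each $Z_k$ is a closed simply connected manifold.

\begin{Lemma}\label{universal}
Let $Z$ be a closed manifold of dimension at most two. Every $k$-family over $Z$ deforms to the pullback of $P_k$ by a map $Z\to Z_k$. Every $k$-family with a section deforms to the pullback of $P_k$, with its tautological section, by a map $Z\to Z_{k+1}$. If $Z$ is a circle, the family and the section extend over a disc.
\end{Lemma}

\begin{proof}
For $k=0$ the first assertion follows from Gromov's theorem $\Symp(\CP^2)\simeq PU(3)$ \cite{Gr}, since the map $Z_0\to BPU(3)$ is $2$-connected. A section extends over a deformation, and a section of $f^*P_k$ is a lift of $f$ to $Z_{k+1}$. So the first assertion for $k$ implies the second for $k$. Blowing up along the section, we see that the second assertion for $k$ implies the first for $k+1$. The last assertion holds because $Z_k$ and $Z_{k+1}$ are simply connected.
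\end{proof}

In particular we recover the known fact that every element of $\Symp_h(M_k,\omega)$ is smoothly isotopic to the identity.

\section{Taming forms}\label{sec-taming}

\subsection*{Inflation}

The first lemma is the tame inflation lemma of McDuff \cite{McD2} and Chakravarthy--Payette--Pinsonnault \cite{CPP}. We include a proof of the case that we need.

\begin{Lemma}\label{inflation}
Suppose that a symplectic form $\omega$ on a closed four-manifold tames $J$, and that $C$ is an embedded $J$-curve with $C^2\geq0$. For every $t\geq0$, some symplectic form in the class $[\omega]+t[C]$ tames $J$.
\end{Lemma}

\begin{proof}
Using a $J$-Hermitian metric, identify a neighborhood of $C$ with a disc bundle $\pi\colon N\to C$ in the normal bundle. Choose a unitary connection whose connection form $\theta$, normalized to have integral one on the circles, satisfies $d\theta=-\pi^*\kappa$ with $\kappa\geq0$. The connection splits $TN$ into two complex line bundles. The resulting almost complex structure differs from $J$ by $O(r)$, where $r$ is the distance to $C$.

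Given a small $\eta>0$, choose a function $\rho(r)$ that equals $-1$ near $r=0$, vanishes for $r\geq\eta$, and satisfies $0\leq r\rho'\leq\eta$. The smooth closed form
\[
\beta=d(\rho\theta)=\rho'\,dr\wedge\theta+|\rho|\,\pi^*\kappa
\]
represents $[C]$. Its first term is $\lambda=\rho'/2\pi r$ times the vertical area form. If $y$ is the vertical part of a vector $v$, then
\[
\beta(v,Jv)\geq\lambda\bigl(|y|^2-cr|y||v|\bigr)-cr|v|^2
\geq-\bigl(\tfrac14c^2\lambda r^2+cr\bigr)|v|^2\geq-c'\eta|v|^2
\]
on the support of $\beta$, with $c$ and $c'$ independent of $\eta$. For small $\eta$, the form $\omega+t\beta$ tames $J$.
\end{proof}

Fix a sequence of distinct points $x_1,x_2,\ldots$ in $M_k$. The \emph{excess} of a $J$-curve $C$ is the number of these points that lie on $C$, minus $\ind C$. Consider a smooth family $\{J_z\}_{z\in Z}$ of almost complex structures, each tamed by a blowup form. We call it \emph{generic} if, for every $z$, the positive excesses of the $J_z$-curves add up to at most $\frac12\dim Z$.

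Transversality for simple curves with point constraints shows that every family has arbitrarily small generic perturbations. Suppose that the $J_z$ are standard on the blowup of a closed ball that avoids the $x_i$. Then the perturbation can be made outside this set, since the only curve inside it is the exceptional sphere, whose excess is zero.

The next lemma adapts the inflation argument of \cite{McD1}.

\begin{Lemma}\label{cone}
Let $\{J_z\}$ be generic, with $\dim Z\leq2$, and fix $z\in Z$. Let $a$ be the class of a blowup form. Suppose that $a$ is positive on all embedded $J_z$-holomorphic spheres of square $-2$ and tori of square $-1$. Then some symplectic form in the class $a$ tames $J_z$. If $\dim Z\leq1$, there are no such spheres or tori.
\end{Lemma}

\begin{proof}
At most one $J_z$-curve has positive excess, and its excess is one. If $\dim Z\leq1$ there is no such curve. By \eqref{adjunction}, a curve of negative square is either an exceptional sphere or has index $-1$. In the second case it is an embedded sphere of square $-2$ or an embedded torus of square $-1$, and it is the curve of positive excess.

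Let $\cO$ be the set of classes of blowup forms that are positive on all $J_z$-curves. By (B2) and (B4), this is a condition on at most one curve. So $\cO$ is an open cone that contains $a$. The classes of forms that tame $J_z$ also make up a non-empty open cone. Hence there is a rational $b\in\cO$ such that $a-b$ contains a taming form. Choose $A=Nb$ as in (B3), with $N$ so large that $A+c_1\in\cO$.

Take a holomorphic cycle in the class $A$ through $I(A)$ of the points $x_i$, none of which lies on a curve of positive excess. Let $C_1,\dots,C_r$ be the distinct components that contain at least one of these points. They have positive index, hence non-negative square. Put $A'=\sum[C_j]$, and let $R$ be the rest of the cycle. Then $A'\cdot R\geq0$, and
\[
2I(A)-2I(A')=(A+c_1)\cdot R+A'\cdot R
\]
is positive unless $R$ is empty. Therefore
\[
I(A)\leq\sum\ind C_j\leq\sum I([C_j])=I(A')-\sum_{i<j}C_i\cdot C_j\leq I(A).
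\]
Equality holds throughout, so $R$ is empty and the $C_j$ are embedded. Starting from the class $a-b$, apply Lemma \ref{inflation} to each $C_j$ with $t=1/N$.
\end{proof}

Taming is an open and convex condition. So if every $J_z$ is tamed by a form in the class $a$, a partition of unity on $Z$ gives such forms depending smoothly on $z$. They may be prescribed over $\partial Z$.

\subsection*{From taming forms to balls}

We need a version, for tame structures, of the blowdown construction of McDuff--Polterovich \cite{MP}. The point is that $J$ does not change.

\begin{Lemma}\label{ball}
Let $J$ be an almost complex structure on a closed four-manifold $X$ that is standard on a coordinate ball $U\subset\C^2$. Let $\Omega$ be a taming symplectic form on the complex blowup at the center of $U$, and suppose that the exceptional sphere $E$ has area $\delta'>\delta>0$. Then $J$ is tamed by a symplectic form $\Omega'$ on $X$ that equals $\Omega$ outside $U$, and for which a dilation $B(\delta)\to U$ is symplectic.

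For a compact family of pairs $(J,\Omega)$ with the same $U$ and $\delta'$, the forms $\Omega'$ can be chosen smoothly, with a fixed dilation.
\end{Lemma}

\begin{proof}
On $U\setminus\{0\}$ we use the function $t=\log|w|^2$ and the metric $|dw|^2/|w|^2$. We pull back functions and forms from $E=\CP^1$ without changing notation. Normalize $d^c$ so that $\sigma=dd^ct$ is the Fubini--Study form of area one. The tangent space is the sum of the radial complex line and its orthogonal complement, which we call vertical and horizontal. The form $\sigma$ is positive on the horizontal line, and $dt\wedge d^ct$ is positive on the vertical line.

Write $\Omega|_E=\delta'\sigma+dd^cf$, where $f$ has mean zero. Radial integration gives
\[
\Omega=\delta'\sigma+dd^cf+d\alpha,\qquad |\alpha|+|d\alpha|=O(e^{t/2}).
\]
Fix $0<\eta<\delta'-\delta$ so small that $\Omega-\eta\sigma$ is taming near $E$. For large $R$, choose a cutoff function $\chi(t)$ that is $0$ for $t\leq-3R$ and $1$ for $t\geq-2R$, with $\chi'=O(R^{-1})$ and $\chi''=O(R^{-2})$. Choose a non-decreasing function $h(t)$ such that
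\begin{itemize}
\item $h=\delta'$ for $t\geq-R$, and $h\geq\delta'-\eta$ for $t\geq-3R$;
\item $h'=\eta/3R$ on $[-3R,-2R]$, and $h'>0$ for $t\leq-3R$;
\item $h$ is a constant multiple of $e^t$ on a neighborhood of $\{h\leq\delta\}$.
\end{itemize}
Put
\[
\Omega'=h\sigma+h'\,dt\wedge d^ct+dd^c(\chi f)+d(\chi\alpha).
\]
This form is closed, and it equals $\Omega$ for $t\geq-R$. For $t\geq-2R$ it is $\Omega-(\delta'-h)\sigma+h'dt\wedge d^ct$, which is taming. For $t\leq-3R$ it is the K\"ahler form $d(h\,d^ct)$. This extends over the origin and makes $\{h\leq\delta\}$ a flat ball of capacity $\delta$.

On the remaining interval, $h\sigma+\chi dd^cf$ is bounded below by a fixed positive multiple of $\sigma$. So for a vector $v$ with horizontal part $x$ and vertical part $y$,
\[
\Omega'(v,Jv)\geq\Bigl(c-\frac{c'}{R}\Bigr)|x|^2+\Bigl(\frac cR-\frac{c'}{R^2}\Bigr)|y|^2-\frac{c'}{R}|x||y|-c'e^{-R}|v|^2,
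\]
where $c,c'>0$ do not depend on $R$. This is positive for large $R$. In a compact family we can use the same $\eta$, $R$, $\chi$ and $h$ throughout.
\end{proof}

\section{Counting tori by knot type}\label{sec-count}

In this section $k=9$, and we write $\Phi=3L-E_1-\dots-E_9$ for the first Chern class. It is primitive, has square zero, and has area $\eps>0$. The \emph{type} of an embedded torus $T\subset M_9$ is the class of the pair $(M_9,T)$ under orientation preserving diffeomorphisms of $M_9$.

\subsection*{Braided tori}

The following result is due to Etg\"u--Park \cite{EP}. We recall the argument in the form that we need.

\begin{Lemma}\label{braids}
For every blowup form on $M_9$ that satisfies \eqref{sizes}, the embedded symplectic tori in the class $3\Phi$ have infinitely many types.
\end{Lemma}

\begin{proof}
Blow up the base points of a general pencil of cubics. By Nakai's criterion, the class $\frac13\Phi+\sum(\frac13-\delta_i)E_i$ is K\"ahler on this elliptic surface. So by (B1) we may assume that a smooth fiber $F$ is symplectic. It has a neighborhood $\nu F=S^1\times S^1\times D^2$ with a product form. Let $\beta\subset S^1\times D^2$ be a connected closed braid with three strands. Then $T_\beta=S^1\times\beta$ is a symplectic torus in the class $3\Phi$.

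Glue $M_9\setminus\nu T_\beta$ to $W=M_9\setminus\nu F$ along their boundaries. Every orientation preserving diffeomorphism of $\partial W$ extends over $W$ \cite[Section 8.3]{GS}. So the resulting manifold depends only on the type of $T_\beta$. It consists of two copies of $W$ and the product of $S^1$ with the exterior of the link formed by $\beta$ and its axis. By \cite[Section 3]{FS1}, its Seiberg--Witten invariant is the two-variable Alexander polynomial of this link. The variables correspond to twice the classes of the tori $S^1\times(\text{meridian})$. These classes are independent: as $W$ is simply connected, Seifert surfaces can be capped off to give dual classes.

Up to a unit, the Alexander polynomial is $\det(1-xB_\beta(t))$, where $B_\beta$ is the reduced Burau matrix \cite{Mo}. Take the braids $(\sigma_1\sigma_2^{-1})^m$ with $3\nmid m$. The trace of $B_\beta(-1)$ is that of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)^m$. Hence the sum of the absolute values of the Seiberg--Witten invariants tends to infinity with $m$.
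\end{proof}

\subsection*{Tori through a section}

\begin{Definition}
A \textbf{pointed family} $P$ over $Z$ is a $9$-family together with a section $s$ and smoothly varying $\omega_z$-tame almost complex structures $J_z$. A \textbf{test curve} over $z$ is a stable $J_z$-holomorphic map of genus one, in the class $3\Phi$, whose image contains $s(z)$. The family is \textbf{clear} if it has no test curves.
\end{Definition}

By Gromov compactness, being clear is an open condition. Let $\cM(P)$ be the space of pairs $(z,T)$, where $T$ is a test curve over $z$ that is an embedded torus. Its expected dimension is $\dim Z-2$, and the type of $T$ is locally constant on it.

The main threat to the compactness of $\cM(P)$ is convergence to a triple cover. Let $C$ be an embedded holomorphic torus in the class $\Phi$, and let $D$ be the Cauchy--Riemann operator on its normal bundle $N$. Let $\tilde C\to C$ be a connected unbranched triple cover, with deck group generated by $\gamma$. Denote the pullbacks of $N$ and $D$ by $\tilde N$ and $\tilde D$, and put
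\[
V=\{\xi\in\Gamma(\tilde N)\mid \xi+\gamma\xi+\gamma^2\xi=0\}.
\]
We call the cover \emph{rigid} if $\tilde D$ is injective on $V$. We call $P$ \emph{regular} if $\cM(P)$ is cut out transversally and all other test curves are rigid triple covers. A clear family is regular.

\begin{Lemma}\label{regular}
Let $P$ be a pointed family over $Z$, with $\dim Z\leq3$, whose restriction to $\partial Z$ is regular. Then $P$ becomes regular after a small perturbation of the $J_z$ over the interior of $Z$.
\end{Lemma}

\begin{proof}
After a generic perturbation, configurations of distinct curves $C_1,\dots,C_r$ in a common fiber form manifolds of dimension $\dim Z+2\sum\ind C_i$. The condition $s(z)\in C_1$ lowers the dimension by two. In particular, $\cM(P)$ is cut out transversally, and every curve has index at least $-1$.

Let $C_1,\dots,C_r$ be the curves that underlie a test curve, with $s(z)\in C_1$. We claim that $\Phi\cdot C_i\geq0$. In genus zero this is the bound on the index. In genus one we must exclude $\Phi\cdot C_i=-1$. By \eqref{adjunction}, such a curve is either an embedded torus of square $-1$ or has positive square. The first case contradicts Lemma \ref{negtori}, and the second contradicts (B4).

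Since $\Phi\cdot3\Phi=0$, it follows that $\Phi\cdot C_i=0$ for all $i$. So the spheres among the $C_i$ have index $-1$ and the tori have index $0$. If there were a sphere, the configuration would lie in a manifold of dimension at most $3-2-2$. Hence there is none, and the domain of the test curve is a smooth torus. As $\Phi$ is primitive, the test curve is an unbranched cover, of degree one or three, of a torus in the class $3\Phi$ or $\Phi$. That torus is embedded by \eqref{adjunction}.

It remains to make the triple covers rigid. Consider the universal moduli space of tori $C$ in the class $\Phi$ through the section, with a choice of triple cover. Its projection to the space of families $\{J_z\}$ is Fredholm of index $\dim Z-2\leq1$. By the Sard--Smale theorem, it is enough to show that the non-rigid covers form a submanifold of codimension two.

Both $D$ and $\tilde D$ have index zero. So the restriction of $\tilde D$ to $V$, viewed as a map to the corresponding summand of the target, has index zero. Suppose that its kernel $K$ is non-zero, and let $K'$ be the orthogonal complement of its image in that summand. The bundle $\tilde N$ has degree zero, and the zeros of a non-trivial solution count positively. Hence evaluation at any point of $\tilde C$ is injective on $K$. As $\Z_3$ acts on $K$ and $K'$ without non-zero fixed vectors, both are the two-dimensional rotation representation. In particular, evaluation identifies $K$ with every fiber of $\tilde N$.

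By finite-dimensional reduction, the nearby non-rigid covers are the zeros of a map to $\operatorname{Hom}_{\Z_3}(K,K')\cong\C$. We show that this map is a submersion. A variation of $J_z$ that vanishes along $C$ keeps $C$ holomorphic and changes $D$ by a term of order zero. This term is determined by the normal derivative of the variation, and it can be any real linear bundle map $Y\colon N\to\Lambda^{0,1}T^*C\otimes N$. The derivative of our map in this direction is the composition of $Y|_K$ with the projection to $K'$. Given $\ell\in\operatorname{Hom}_{\Z_3}(K,K')$, define $Y$ over $\tilde C$ by
\[
Y(\xi(x))=(\ell\xi)(x),\qquad \xi\in K,\ x\in\tilde C .
\]
It is $\Z_3$-invariant, so it descends to $C$, and it induces $\ell$.
\end{proof}

\begin{Lemma}\label{compact}
If $P$ is regular, then $\cM(P)$ is compact.
\end{Lemma}

\begin{proof}
Otherwise Gromov compactness gives a sequence $(z_j,T_j)$ that converges to a rigid triple cover $\tilde C\to C$. The convergence is smooth, because the limit has a smooth domain. In a tubular neighborhood of $C$, the torus $T_j$ is then the graph of a section $\xi_j$ of $\tilde N$, and $\xi_j\to0$ smoothly.

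The condition that a graph be $J_{z_j}$-holomorphic is a first order equation, and both $\xi_j$ and $\gamma\xi_j$ satisfy it. Subtracting, we see that $\zeta_j=\xi_j-\gamma\xi_j$ solves a linear equation $D_j\zeta_j=0$, whose coefficients converge to those of $\tilde D$. Now $\zeta_j\in V$, so rigidity and the elliptic estimate give
\[
\|\zeta_j\|_{W^{1,2}}\leq c\,\|(\tilde D-D_j)\zeta_j\|_{L^2}.
\]
Hence $\zeta_j=0$ for large $j$. This is impossible, since $T_j$ is embedded.
\end{proof}

If $Z$ is oriented and $P$ is regular, then $\cM(P)$ has its usual orientation. When $Z$ is a surface and $P$ is clear over $\partial Z$, we let
\[
N_\tau(P)\in\Z
\]
be the signed number of points of $\cM(P)$ of type $\tau$. For a given $P$ it vanishes for all but finitely many $\tau$. Over closed surfaces the exceptions can be chosen once and for all.

\begin{Lemma}\label{closed}
There is a finite set $\cT_0$ of types such that $N_\tau(P)=0$ for every $\tau\notin\cT_0$ and every regular pointed family $P$ over a closed oriented surface.
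\end{Lemma}

\begin{proof}
The oriented bordism group $\Omega_2(Z_{10})=H_2(Z_{10})$ is finitely generated. Represent generators by maps from closed surfaces, pull back $P_9$ with its tautological section, and choose regular almost complex structures. The resulting moduli spaces are finite. Let $\cT_0$ be the set of types that occur in them.

By Lemma \ref{universal}, there is a pointed family over an oriented three-manifold that is a cobordism from $P$ to a disjoint union of copies of these families, with either orientation. By Lemma \ref{regular} we may take it to be regular. By Lemma \ref{compact}, the part of type $\tau$ of its moduli space is a compact oriented one-manifold. If $\tau\notin\cT_0$, the boundary of this one-manifold is the part of type $\tau$ of $\cM(P)$.
\end{proof}

Let $\Lambda$ be the free abelian group on the types outside $\cT_0$. Let $Q$ be a clear pointed family over an oriented circle. By Lemmas \ref{universal} and \ref{regular}, it extends to a regular pointed family $P$ over a disc. Put
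\begin{equation}\label{link}
q(Q)=\sum_{\tau\notin\cT_0}N_\tau(P)\,\tau\in\Lambda .
\end{equation}

\begin{Corollary}\label{linking}
The element $q(Q)$ does not depend on $P$. For a clear pointed family over a compact oriented surface, the values of $q$ on the boundary circles add up to zero.
\end{Corollary}

\begin{proof}
Glue two choices of $P$ together, or cap off the boundary circles, and apply Lemma \ref{closed}.
\end{proof}

\section{The case of a large tenth blowup}\label{sec-infinite}

We prove Theorem \ref{main}(i). Assume that $\delta_{10}>3\eps$.

\begin{noTitle}\label{hom}
\textbf{We construct a homomorphism $q\colon\pi_0\Symp_h(M_k,\omega)\to\Lambda$.}
Take a $k$-family with constant sizes $\delta_1,\dots,\delta_k$, and blow down $E_k,\dots,E_{10}$ in turn. We get a $9$-family that contains a bundle of balls $B(\delta_{10})$. Let $s$ be the section of centers, and choose tame almost complex structures that are standard on these balls. By the monotonicity inequality, a closed holomorphic curve through the center of such a ball has area at least $\delta_{10}$. A test curve would have area $3\eps$. So this pointed family is clear.

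Apply this to the mapping torus of $\varphi\in\Symp_h(M_k,\omega)$, and let $q(\varphi)$ be the element \eqref{link} of the resulting family over the circle. All the choices in the construction extend from the boundary of the base to its interior. So Corollary \ref{linking}, applied over an annulus, shows that $q(\varphi)$ depends only on the mapping class of $\varphi$. Applied over a pair of pants, it shows that $q(\varphi\psi)=q(\varphi)+q(\psi)$.
\end{noTitle}

Let $\omega_9$ be a blowup form on $M_9$ with sizes $\delta_1,\dots,\delta_9$. Let $T$ be an embedded $\omega_9$-symplectic torus in the class $3\Phi$, of type $\tau\notin\cT_0$.

\begin{noTitle}\label{meridian}
\textbf{We construct a clear family $Q$ over the circle with $q(Q)=\pm\tau$.}
Take a flat torus of area $3\eps$ and a flat unitary line bundle over it with non-trivial holonomy. The total space is a flat K\"ahler surface. Since $T^2=0$, a neighborhood of the zero section is symplectomorphic to a neighborhood of $T$. Transport the complex structure, and extend it to an $\omega_9$-tame $J$ on $M_9$. The normal operator of $T$ is the $\bar\partial$-operator of a non-trivial line bundle of degree zero, so it is invertible.

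Choose $p\in T$ and a small normal disc $\Delta$ centered at $p$. Consider the constant family $(M_9,\omega_9,J)$ over $\Delta$, with the section $s(z)=z$. We have $T^2=T\cdot3\Phi=0$. So by positivity of intersections, a test curve through $p$ has $T$ as a component, and by comparing areas it equals $T$. As the normal operator is invertible, $T$ is isolated among the stable maps in its class. Gromov compactness now shows that, for small $\Delta$, the only test curve of the family is $T$ itself, over $z=p$.

This point of the moduli space is cut out transversally, because the normal operator is invertible and $\Delta$ is transverse to $T$. Hence the restriction $Q$ of the family to $\partial\Delta$ is clear, and $q(Q)=\pm\tau$.
\end{noTitle}

\begin{noTitle}\label{realize}
\textbf{We claim that $\tau$ is in the image of the homomorphism $q$.}
Suppose first that $k=10$. In a flat chart around $p$, cut off the translation from $z$ to $p$ to a Hamiltonian diffeomorphism, smoothly in $z$. Applying these diffeomorphisms to $Q$, we get a loop of $\omega_9$-tame structures $J_z$, with the constant section $p$. All the $J_z$ are standard on a fixed Darboux ball $U$ centered at $p$.

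Their complex blowups $\tilde J_z$ at $p$ are tamed by a blowup form on $M_{10}$ with a small tenth size. Perturb the loop outside $U$ so that $\{\tilde J_z\}$ is generic in the sense of Section \ref{sec-taming}. A small perturbation is joined to the original loop through clear families, so it does not change $q$.

Choose $\delta'>\delta_{10}$ such that $a'=(1;\delta_1,\dots,\delta_9,\delta')$ is still the class of a blowup form. The base is one-dimensional, so Lemma \ref{cone} gives a smooth loop of forms $\Omega_z$ in the class $a'$ that tame the $\tilde J_z$. Lemma \ref{ball} then gives a loop of forms $\Omega'_z$ on $M_9$ in the class $[\omega_9]$ that tame the $J_z$. It also gives an embedding of $B(\delta_{10})$, centered at $p$, that is symplectic for every $\Omega'_z$ and holomorphic for every $J_z$.

Denote the pointed family $(M_9,\Omega'_z,J_z,p)$ by $Q'$. The forms $(1-t)\omega_9+t\Omega'_z$ all tame $J_z$, and being clear depends only on $J_z$ and $p$. Corollary \ref{linking} therefore gives $q(Q')=q(Q)=\pm\tau$.

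Now blow up the ball $B(\delta_{10})$ symplectically in each fiber of $Q'$. The result is a $10$-family with constant sizes $\delta_1,\dots,\delta_{10}$. So it is the mapping torus of some $\varphi\in\Symp_h(M_{10},\omega)$. The family $Q'$ is one of the allowed choices in \ref{hom}, whence $q(\varphi)=\pm\tau$.

If $k>10$, then $(M_k,\omega)$ is the blowup of this $M_{10}$ at balls of capacities $\delta_{11},\dots,\delta_k$. The space of symplectic embeddings of these balls is connected \cite{McD1}. So after a Hamiltonian isotopy, $\varphi$ is the identity near them. It then lifts to an element of $\Symp_h(M_k,\omega)$ with the same value of $q$.
\end{noTitle}

By Lemma \ref{braids}, the claim applies to infinitely many types $\tau$. Composing $q$ with the projection of $\Lambda$ to their span proves Theorem \ref{main}(i). \qed

\section{The case of a small tenth blowup}\label{sec-trivial}

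We prove Theorem \ref{main}(ii). Assume that $\delta_{10}<\eps$. Put $a=[\omega]$, and let $\varphi\in\Symp_h(M_k,\omega)$.

\begin{noTitle}\label{fill}
\textbf{We extend the mapping torus of $\varphi$ over a disc, using only the classes $ta+(1-t)L$ with $0<t\leq1$.}
Choose generic tame structures on the fibers of the mapping torus. All holomorphic spheres then have positive Chern number. So in each fiber, $E_1,\dots,E_k$ are represented by disjoint embedded holomorphic spheres. Blow them all down. Since $\Symp(\CP^2)$ is connected, we get a loop of packings of $\CP^2$ by $k$ balls.

Shrink the capacities of the balls by a common factor $t$. The configuration space of $k$ ordered points in $\CP^2$ is simply connected. So for small $t$ the loop of unparametrized balls extends over a disc. Blowing up gives the required family.
\end{noTitle}

\begin{noTitle}
\textbf{We claim that the extension can be chosen with constant class $a$.}
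Trivialize the smooth bundle over the disc, and choose a generic family of tame structures $J_z$. We verify the hypothesis of Lemma \ref{cone} at every $z$. For tori of square $-1$ it follows from Lemma \ref{negtori}.

Let $S=(d;m_1,\dots,m_k)$ be an embedded $J_z$-holomorphic sphere of square $-2$. Its area $t\,a\cdot S+(1-t)d$ is positive, so $a\cdot S>0$ if $d\leq0$. Suppose that $d>0$. Every other $J_z$-curve has non-negative index. It is therefore exceptional or of non-negative square, and so it pairs non-negatively with $L$. As $L\cdot E_i=0$, the sphere $S$ is not a component of a stable curve in the class $E_i$. Hence $m_i\geq0$ for all $i$. Since $\sum m_i=3d$, we get
\[
a\cdot S=d-\sum m_i\delta_i>0 .
\]

Lemma \ref{cone} now gives a smooth family of symplectic forms in the class $a$ over the disc, which agrees with the given forms over the boundary. By Moser's theorem, $\varphi$ is symplectically isotopic to the identity. As $H^1(M_k)=0$, it is Hamiltonian. \qed
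\end{noTitle}

\section{Consequences and further remarks}\label{sec-remarks}

\begin{proof}[Proof of Corollary \ref{projective}]
We first show that
\[
(103;34,\dots,34,10)=34\Phi+L-10E_{10}
\]
is ample on a very general blowup at ten points. Its square is $105$. Choose nine very general points, so that the cubic through them is the only curve orthogonal to $\Phi$. The class $H=34\Phi+L$ is ample on $M_9$, and $H^2=205$.

Let $C$ be an irreducible curve of multiplicity $m\geq1$ at a very general tenth point. If $m=1$, then $H\cdot C\geq34$. If $m\geq2$, we use the inequality $C^2\geq m(m-1)$ of Ein--Lazarsfeld \cite{EL}. With the Hodge index theorem it gives
\[
(H\cdot C)^2\geq205\,m(m-1)>100\,m^2 .
\]
In both cases $H\cdot C>10m$, and Nakai's criterion applies.

After division by $103$ the class satisfies \eqref{sizes}, with $3\eps=9/103$ and $\delta_{10}=10/103$. Perform $k-10$ further small blowups, and perturb to a rational ample class with $\delta_1>\dots>\delta_k$. Theorem \ref{main}(i) applies to a K\"ahler form in this class, and hence to its integral multiples.

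By \eqref{third}, each $E_i$ is the only exceptional class of its area. So every symplectomorphism fixes the $E_i$ and $c_1$, and is homologically trivial. By Lemma \ref{universal} it is smoothly isotopic to the identity. There is no Lagrangian sphere, since its Dehn--Seidel twist would act on homology by a reflection.
\end{proof}

\begin{proof}[Proof of Corollary \ref{balls}]
We regard the interior of $B(1)$ as the complement of a line in $\CP^2$. Blowing up a loop of packings and taking the monodromy defines a homomorphism from either fundamental group to $\pi_0\Symp_h(M_k,\omega)$. It suffices to show that it is onto; cf.\ \cite{LP}.

Let $\varphi\in\Symp_h(M_k,\omega)$, and let $\Sigma$ be the union of the line at infinity and the $k$ exceptional spheres. A generic path of tame structures, with two point constraints for the line, gives a symplectic isotopy from $\varphi(\Sigma)$ to $\Sigma$. So we may assume that $\varphi$ preserves $\Sigma$. The groups $\Symp(S^2)$ and $C^\infty(S^2,S^1)$ are connected, so we may further assume that $\varphi$ is the identity near $\Sigma$.

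Then $\varphi$ descends to a compactly supported symplectomorphism of the open ball that is the identity on the packing. By Gromov's theorem \cite{Gr}, it is isotopic to the identity through compactly supported symplectomorphisms. Applying the isotopy to the packing gives the required loop.
\end{proof}

\begin{Remark}
A quasi-projective variety has a finitely generated fundamental group. So for the polarized surfaces of Corollary \ref{projective}, the monodromy of any algebraic family has infinite index in the symplectic mapping class group.
\end{Remark}

\begin{Remark}
Suppose that $k\geq12$ and that all the blowups have the same size $\delta$. The volume inequality gives $\delta<3/10$, so Theorem \ref{main}(ii) applies for every possible $\delta$, although $c_1\cdot[\omega]=3-k\delta$ may be negative.
\end{Remark}

\begin{Remark}
For the forms of Theorem \ref{main}(ii), every homologically trivial symplectic cyclic action is generated by a Hamiltonian diffeomorphism. For the forms of part (i), the homomorphism $q$ vanishes on periodic maps, because $\Lambda$ is torsion free. Our method does not decide whether a homologically trivial periodic symplectomorphism of a rational surface is always Hamiltonian.
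\end{Remark}

\end{document}
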